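\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{corol}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}
\newcommand{\cO}{\mathcal O}
\newcommand{\B}{\mathcal B}
\newcommand{\N}{\mathcal N}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\LL}{\mathcal L}
\newcommand{\HH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\DD}{\mathbb D}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\title[Uhlenbeck spaces for tilt stability]{Projective moduli spaces of Uhlenbeck type\\ for tilt-semistable complexes}
\author{Claude}
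\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct projective moduli spaces of Uhlenbeck type for tilt stability on a smooth complex projective variety of any dimension $n\ge3$. Refining tilt stability by the Hilbert polynomial gives a proper good moduli space, and we prove that the Bayer--Macr\`i determinant line bundle is semiample on its normalization. The resulting morphism contracts a curve exactly when the hull of the graded object and a cycle of codimension three are constant along it. In particular, the moduli space of tilt-stable complexes is projective whenever there are no strictly semistable ones.
\end{abstract}
\maketitle

\section{Introduction}
Let $X$ be a smooth complex projective variety of dimension $n$. For $n=2$, Le Potier \cite{LP} and J.~Li \cite{Li} proved that a certain determinant line bundle on the Gieseker moduli space is semiample. Its sections, which are obtained by restricting sheaves to curves, define the Uhlenbeck compactification. A point of this space records the double dual of the Jordan--H\"older graded sheaf together with a zero-cycle \cite[Ch.~8]{HL}. The construction was extended to higher dimensions by Greb and Toma \cite{GT}, and to pure sheaves and truncated Hilbert polynomials by Pavel \cite{P1,P2}.

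For complexes, the counterpart of slope stability is the tilt stability of Bayer, Macr\`i and Toda \cite{BMT}. On a surface it is a Bridgeland stability condition. For $n\ge3$ it is only a weak one, since it ignores sheaves supported in codimension three. Its behaviour in families is studied in \cite{PT,BLM,LM}, where proper moduli spaces are obtained in dimension two or after a further tilt. Projectivity of moduli spaces for the stability conditions of \cite{LLL} has recently been proved \cite{X1,X2}. On a threefold, tilt-semistable objects become Bridgeland semistable whenever the second tilt of \cite{BMT} gives a stability condition, so for $n=3$ our results overlap with those papers; compare \cite{Ta}. For $n\ge4$ the ignored sheaves have moduli of their own, beyond their supports. To our knowledge, the existence of projective moduli spaces for tilt stability has remained open there.

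The main result of this paper is the construction of such spaces for every $n\ge3$, all rational tilt parameters and every class $v$ of finite slope. We first obtain a proper good moduli space $M^G(v)$ of Gieseker type (Theorem \ref{gieseker}). We then show that the determinant line bundle $\LL$ is semiample on every normal complete family of tilt-semistable complexes (Theorem \ref{semiample}). This gives a morphism $\gamma$ from the normalization of $M^G(v)$ onto a projective scheme $M^U(v)$, whose fibres we determine (Theorem \ref{main}). If all semistable objects of class $v$ are stable, their moduli space is itself projective (Corollary \ref{proj}). No inequality for $\ch_3$ is assumed.

The sections of $\LL$ come from restriction to surfaces. We do not need the restriction of a semistable complex to be semistable. Restriction preserves morphisms between the stable factors, and by the slice theorem of \cite{AHR} this suffices to produce \emph{local} theta functions near each prospective fibre of $\gamma$. They define $\gamma$ as a map of complex spaces. To see that $\LL$ is ample on the image we use the positivity argument of \cite{BM}, King's semi-invariants \cite{Ki}, and an induction on walls like the one that proves the Bogomolov inequality in \cite{BMT,BMS}.

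\section{Hulls and cycles of tilt-semistable complexes}
Let $n\ge3$. Fix a very ample divisor $H$, a class $B\in NS(X)_\Q$ and a rational number $t>0$. With $\ch^B=e^{-B}\ch$, set
$$r=H^n\ch_0,\qquad d=H^{n-1}\ch_1^B,\qquad c=H^{n-2}\ch_2^B-tr .$$
Let $\B\subset D^b(X)$ consist of the complexes $E$ with cohomology in degrees $-1,0$, such that $\HH^{-1}(E)$ is torsion free with Harder--Narasimhan slopes $d/r\le0$, while $\HH^0(E)$ modulo torsion has slopes $>0$. Let $\N$ be the category of sheaves supported in codimension $\ge3$. Restrictions of complexes are derived. A \emph{family} over $T$ is a perfect complex on $T\times X$ with fibres in $\B$. We use the following known facts.
\begin{itemize}
\item[(B1)] $\B$ is a noetherian heart and $\N$ is a Serre subcategory. On $\B$ one has $d\ge0$. If $d=0$ then $c\ge0$, with equality only on $\N$. The slope $c/d$ admits Harder--Narasimhan filtrations, and semistable objects satisfy $2rH^{n-2}\ch_2^B\le d^2$. See \cite{BMT,BMS}, and \cite{PT,LM} for arbitrary dimension.
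\item[(B2)] Belonging to $\B$ is an open condition \cite[Appendix]{AB}, \cite[\S9]{LM}. Over a discrete valuation ring essentially of finite type, an object over the fraction field extends to a family. A filtration of the generic fibre of such a family extends to one whose factors are families \cite{AP}, \cite[\S7]{AHH}.
\item[(B3)] For a family $\E$ over a smooth projective curve, the complex $\Phi(A)=R\mathrm{pr}_{X*}(\E\otimes A)$ lies in $\B$ when $A$ is a high power of an ample line bundle \cite{AP}, \cite[\S3]{BM}.
\end{itemize}

Given $E\in\B$ with $d(E)>0$, put $\theta=c-\frac{c(E)}{d(E)}\,d$. We call $E$ \emph{weakly semistable} if $\theta(F)\le0$ for all $F\subset E$. It is \emph{semistable} if in addition it has no nonzero subobject in $\N$, and \emph{stable} if moreover $\theta(F)<0$ whenever $0<d(F)<d(E)$. The last two are the usual notions of tilt (semi)stability. A semistable object has no nonzero subobject with $d=0$. We also use these notions over extension fields of $\C$, always in the geometric sense.

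A \emph{two-term complex} is one of the form $E=[M\to P]$, in degrees $-1,0$, with $M$ torsion free and $P$ locally free. All sheaves and all objects of $\B$ have this form. Let $\Sing(E)$ be the locus where $M$ is not locally free. Call $E$ \emph{pure} if $M$ satisfies Serre's condition $S_2$, and \emph{saturated} if $M$ satisfies $S_3$. Both properties are open in families and pass to general hypersurface sections.

At a point $y$ of codimension $e$ one has $H^i_y(E)=H^{i+1}_y(M)$ for $i+1<e$. Hence $E$ is pure if and only if it receives no nonzero map from a sheaf of codimension $\ge2$. A pure $E$ is saturated if and only if $H^1_y(E)=0$ whenever $e\ge3$. By (B1), a weakly semistable object is semistable if and only if it is pure.

By a \emph{sufficiently general surface} we mean a smooth intersection of $n-2$ divisors in multiples of $H$, chosen one after the other, each general of large degree.

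\begin{lemma}\label{hull}
Let $F,G$ be two-term complexes.
\begin{enumerate}
\item If $G$ is saturated, removing a closed set of codimension $\ge3$ does not change $\Ext^i(F,G)$ for $i\le0$.
\item If $G$ is saturated, restriction to a sufficiently general surface does not change $\Ext^i(F,G)$ for $i\le0$.
\item If $F$ is pure, there is a unique triangle $F\to F^\sharp\to Q$ with $F^\sharp$ saturated and $Q\in\N$.
\item On a regular scheme, consider complexes that are locally given by vector bundles in degrees $-1,0$. Removing a closed set of codimension $\ge4$ does not change $\Ext^i$ between them for $i\le1$. In particular, iterated extensions of given such complexes extend uniquely across that set.
\end{enumerate}
\end{lemma}
\begin{proof}
The local cohomology of $R\HH om(F,G)$ along the closed set vanishes in degrees $\le1$ in case (1), and in degrees $\le2$ in case (4).

In (2), $F\otimes G^\vee$ has cohomology in degrees $\le n-2$. Serre duality and Serre vanishing give $\Ext^i(F,G(-a))=0$ for $i\le1$ and $a\gg0$. Restrict to a general divisor in $|aH|$ and repeat.

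In (3), $Z=\Sing(F)$ has codimension $\ge3$. So $Q=\HH^1_Z(F)=\HH^2_Z(M)$ is coherent by Grothendieck's finiteness theorem \cite[VIII]{SGA}. The cone of $Q[-1]\to F$ is saturated, and uniqueness follows from (1).
\end{proof}

We call $F^\sharp$ the \emph{hull} of $F$. If $F$ is (semi)stable, so is $F^\sharp$.

A \emph{semibrick} in a triangulated category is a collection of objects with no negative $\Ext$ groups among them, no morphisms between distinct members, and division rings as endomorphism rings. Its extension closure is an abelian category of finite length, whose simple objects are the members. This standard fact follows by induction on the length, since a nonzero map from a member to an object of the closure has its cone in the closure.

A nonzero map between stable objects of equal slope has kernel and cokernel in $\N$. So the saturated stable objects of a given slope form a semibrick. Now pass to the quotient of $D^b(X)$ by the complexes supported in codimension $\ge4$. By the depth condition, we still have a semibrick after adding the objects $\cO_Y[-1]$, where $Y$ runs over the subvarieties of codimension three. (For slope stability on surfaces this viewpoint is used in \cite{Ta}.)

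A semistable $E$ has a \emph{Jordan--H\"older filtration}, that is, one with stable factors $F_j$ of the same slope. Set
$$\kappa(E)=\Big(\bigoplus_jF_j^\sharp,\ \sum_j[F_j^\sharp/F_j]\Big),$$
where brackets denote the associated cycle of codimension three. This is the list of composition factors of $E$ in the extension closure of the enlarged semibrick. Therefore $\kappa(E)$ does not depend on the filtration. Regarded as an element of a free abelian group, it is additive in exact sequences of semistable objects of equal slope.

\section{A proper moduli space of Gieseker type}
\subsection{Boundedness and openness}
Let $\Sigma$ be the set of pairs $\sigma=(D,w)\in NS(X)_{\mathbb R}\times\mathbb R$ with $DH^{n-1}=0$ and $2wH^n>-D^2H^{n-2}$. It is convex by the Hodge index theorem. The function
$$c_\sigma=H^{n-2}(\ch_2^B-D\ch_1^B)-wr$$
is affine in $\sigma$. It is the function $c$ for the twist $B+D$ and a positive value of $t$, while $\B$ and $d$ are unchanged. We write $\theta_\sigma$ for the corresponding $\theta$.

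Write Hilbert polynomials as $P_E(m)=\sum a_k(E)m^{n-k}/(n-k)!$. Two theorems on sheaves will be needed.
\begin{itemize}
\item[(G)] For quotients of the sheaves in a bounded family, $a_k$ is bounded below once $a_0,\dots,a_{k-1}$ are bounded. The quotients with finitely many Hilbert polynomials are bounded, and so are the pure quotients of codimension $j$ with $a_j,a_{j+1}$ bounded \cite[\S2]{Gr}.
\item[(L)] Pure sheaves of codimension $j$ satisfying $S_2$, with $a_j,a_{j+1}$ fixed, maximal slope bounded above and $a_{j+2}$ bounded below, are bounded \cite[Thm.~4.4]{La}.
\end{itemize}

\begin{lemma}\label{finite}
Let $E$ range over a bounded family in $\B$, let $\Sigma_0\subset\Sigma$ be compact, and let $C\in\mathbb R$. The subobjects $F\subset E$ with $c_\sigma(F)\ge C$ for some $\sigma\in\Sigma_0$ give only finitely many numbers $d(F)$ and functions $\sigma\mapsto c_\sigma(F)$.
\end{lemma}
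\begin{proof}
Fix $\sigma$. Let $J$ be the saturation of the image of $\HH^{-1}(E)$ in $\HH^{-1}(E/F)$. Let $F'$ be $\HH^0(F)$ modulo torsion, and $F''$ the image of that torsion in $\HH^0(E)$. Then
$$[F]=[J]-[\HH^{-1}(E)]+[F']+[F''].$$
The rank and slopes of $J$ are bounded. The Harder--Narasimhan factors of $F'$ have positive degrees with sum at most $d(E)$. So Bogomolov's inequality bounds $c_\sigma(J)$ and $c_\sigma(F')$ above, and (G) does the same for $c_\sigma(F'')$.

By convexity the affine functions $c_\sigma(F)$ are uniformly bounded above near $\Sigma_0$. Those that are $\ge C$ somewhere on $\Sigma_0$ thus form a bounded subset of a lattice. Finally $0\le d(F)\le d(E)$.
\end{proof}

In particular, stability of a given object is open in $\sigma$, and its walls are rational and locally finite. Put $\DD E=R\HH om(E,\omega_X)[1]$, so that $a_k(\DD E)=(-1)^{k-1}a_k(E)$. The next lemma is the usual description of the large volume limit.

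\begin{lemma}\label{large}
Fix a rational $D$, and let $E$ be weakly semistable for all $w\gg0$.
\begin{enumerate}
\item If $r(E)\ge0$, then $E$ is a sheaf. If $E$ is also pure, it is torsion free and slope semistable, or it is a pure sheaf of codimension one, semistable for $c_\sigma/d$.
\item If $r(E)<0$, then $\HH^0(E)$ has codimension $\ge2$, $\Sing(E)$ has codimension $\ge3$, and $F=\HH^0(\DD E)$ is torsion free and slope semistable. If $E$ is pure, $E^\sharp=\tau_{\le0}\DD F^\sharp$.
\item Suppose $B+D\in\frac12K_X+\Q H$ and $E$ is stable for $w\gg0$. Then the restriction of $E$ in case (1), or of $F$ in case (2), to a sufficiently general surface is Gieseker stable.
\end{enumerate}
\end{lemma}
\begin{proof}
Letting $w\to\infty$ gives $r(E')\ge r(E)d(E')/d(E)$ for all $E'\subset E$. Applying this to $\HH^{-1}(E)[1]$ and to Harder--Narasimhan subsheaves gives (1). If $r(E)<0$, it shows that $\HH^0(E)$ has codimension $\ge2$ and that $\HH^{-1}(E)$ is slope semistable.

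Weak semistability implies purity at points of codimension two. So $\Sing(E)$ has codimension $\ge3$, and $F\to\DD E$ is an isomorphism in codimension two. Also $F$ embeds in $\HH^{-1}(E)^\vee\otimes\omega_X$, with cokernel of codimension $\ge2$. For any torsion-free sheaf $F'$, local duality shows that $\tau_{\le0}\DD F'$ is saturated and agrees with $\DD F'$ in codimension two. Now (2) follows from Lemma \ref{hull}(1).

In (3), $d-a_1$ is a multiple of $a_0$, and $c_\sigma-a_2$ is a combination of $a_0,a_1$. If $r(E)=0$, then $E$ is therefore a slope-stable pure sheaf. If $r(E)>0$ it is \emph{$2$-stable}, that is, stable for the lexicographic order on $(a_1/a_0,a_2/a_0)$. If $r(E)<0$, let $F''$ be a torsion-free quotient of $F$ of the same slope and smaller positive rank. The map $\tau_{\le0}\DD F''\to E^\sharp$ in $\B$ has kernel in $\N$. Stability gives $a_2(F'')/a_0(F'')>a_2(F)/a_0(F)$, so $F$ is $2$-stable.

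We conclude by Pavel's restriction theorems. Restriction to a general divisor of large degree preserves $2$-stability of torsion-free sheaves in dimension $\ge3$ \cite[Thm.~1.2]{P2}, and slope stability of pure sheaves of dimension $\ge2$ \cite{P1}.
\end{proof}

Call a set of complexes \emph{tame} if it has these three properties: $a_0,a_1,a_2$ are bounded; $a_k$ is bounded above on each subset where $a_0,\dots,a_{k-1}$ are bounded; each subset with finitely many Hilbert polynomials is a bounded family. By induction on $k$, the extensions of members of two tame sets form a tame set. If their Hilbert polynomial is fixed, both factors range over bounded families.

\begin{prop}\label{bounded}
The semistable objects with given $(r,d,c)$ form a tame set.
\end{prop}
\begin{proof}
We use induction on $d$, for all $t$ at once. Consider first the objects that stay semistable for all larger $t$, and apply Lemma \ref{large}. The class $\ch_1$ takes finitely many numerical values, by the Bogomolov and Hodge inequalities if $r\ne0$, and because it is effective of fixed degree if $r=0$. So $a_2$ is bounded.

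By (G) it suffices to present $E$ as the kernel of an epimorphism from an object $G$ onto a sheaf, where $G$ is bounded once $a_3(E)$ is bounded below. For $r\ge0$ take the $S_2$-hull of the sheaf $E$ and use (L). For $r<0$ take $G=E^\sharp$. Here $F^{\vee\vee}$ is bounded by (L), and $F^{\vee\vee}/F^\sharp$ is zero or a pure sheaf of codimension two. The complex $\DD F^\sharp$ agrees with $E^\sharp$ in codimension three, so $a_3(F^\sharp)=a_3(E^\sharp)\ge a_3(E)$. By (G), $F^\sharp$ is bounded, and hence so is $E^\sharp$.

Any other $E$ fits, at the last value $t'\ge t$ where it is semistable, in a sequence $0\to E_1\to E\to E_2\to0$ of semistable objects of equal slope with $x=r_1-rd_1/d\neq0$. With $e=H^{n-2}\ch_2^B$ we have $e_1=t'x+ed_1/d$ and $e_2=-t'x+ed_2/d$. Multiply the inequalities $2r_ie_i\le d_i^2$ by $d_2$ and $d_1$ respectively, and add them. This gives
$$2t'x^2d^2\le d_1d_2(d^2-2re).$$
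As $x$ lies in a discrete group, there are finitely many possibilities for $t'$ and $(r_i,d_i,e_i)$. Since $d_i<d$, induction applies.
\end{proof}

Fix a numerical class $v$ with $d(v)>0$ and order $\Q\times\Q[m]$ lexicographically, polynomials being compared for $m\gg0$. Put
$$p(F)=\Big(\theta(F),\ P_F-\frac{d(F)}{d(v)}P_v\Big).$$

\begin{defin}
An object $E\in\B$ of class $v$ is G-semistable if $p(F)\le0$ for all $F\subset E$. It is G-stable if the inequality is strict for $0\ne F\ne E$.
\end{defin}
Stable objects are G-stable, and G-semistable objects are semistable.

\begin{prop}\label{open}
Semistability, stability, G-semistability and G-stability are open in families.
\end{prop}
\begin{proof}
An object of $\B$ has no nonzero subobject with $d=0$ if and only if it is pure and also lies in the heart for $B-\epsilon H$, for some $\epsilon>0$. This is an open condition, so we assume it for all fibres.

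If a fibre $E$ fails one of the four properties, this is witnessed by a subobject $F$ which is either the first Harder--Narasimhan factor, or has the slope of $E$ and semistable quotient. By Lemma \ref{finite} and Proposition \ref{bounded}, $F$ and $E/F$ range over tame sets, hence over bounded families. So the locus of failure is constructible. It is stable under specialization by (B2).
\end{proof}

Consider a family of semistable objects over a variety $T$. A Jordan--H\"older filtration of the geometric generic fibre, and the hulls of its factors, spread out over an \'etale open of $T$. By openness they induce Jordan--H\"older filtrations and hulls on the general fibres. Noetherian induction then shows that
\begin{equation}\label{constr}
\{(s,s')\mid\kappa(\E_s)=\kappa(\E_{s'})\}\ \text{ is constructible in }T\times T.
\end{equation}

\subsection{Families over a curve}
For a family $\E$ over $T$ and $u\in K(X)$, let $\lambda_\E(u)=\det R\mathrm{pr}_{T*}(\E\otimes u)$. By Riemann--Roch there is a class
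$$u_\theta\in[\cO_H]^{n-2}K(X)_\Q\quad\text{with}\quad\chi(F\cdot u_\theta)=-\theta(F)\ \text{ for all }F.$$
We fix a positive integral multiple $u$ of $u_\theta$ and set $\LL=\lambda_\E(u)$. Over a smooth projective curve $\Gamma$, Riemann--Roch gives $\deg\lambda_\E(u_\theta)=-\theta(\Phi(A))$ for every line bundle $A$. The following is a form of the positivity lemma of \cite{BM}.

\begin{lemma}\label{curve}
Let $\E$ be a family over $\Gamma$ with a semistable fibre $\E_q$.
\begin{enumerate}
\item For $k\gg0$, $\Phi(\cO(kq))$ is an iterated extension of subobjects of $\E_q$. Hence $\deg\LL\ge0$.
\item If all fibres are semistable and $\deg\LL=0$, then $\kappa$ is constant on $\Gamma$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Use the triangles $\Phi(\cO(kq-q))\to\Phi(\cO(kq))\to\E_q$. The $\B$-cohomology in negative degrees is independent of $k$, so it vanishes by (B3). In degree zero we get objects $K_{k-1}\subset K_k$ with $K_k/K_{k-1}\subset\E_q$. For $k\ll0$ the number $d(K_k)$ is constant. As $\E_q$ is semistable, $K_k=K$ is then constant too.

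The complex $R\mathrm{pr}_{\Gamma*}R\HH om(K,\E)$ has fibres in degrees $\ge0$. So it has no negative cohomology, and its cohomology sheaf $\mathcal V$ in degree zero is locally free. Thus $\Hom(K,K_k)=H^0(\mathcal V(kq))=0$ for $k\ll0$, and $K=0$.

(2) The subobjects in (1) now have $\theta=0$. Applying this to $\E\otimes A$, we see that $\Phi(A(kq))$ is semistable for $k\gg0$. The element $\kappa(A)=\kappa(\Phi(A(kq)))-k\kappa(\E_q)$ is independent of large $k$, and $\kappa(A(s))-\kappa(A)=\kappa(\E_s)$ for each $s\in\Gamma$. So $s\mapsto\kappa(\E_s)$ induces a homomorphism from $\operatorname{Pic}\Gamma$ to a free abelian group. It kills the divisible group $\operatorname{Pic}^0\Gamma$.
\end{proof}

\begin{thm}\label{gieseker}
The G-semistable objects of class $v$ form an algebraic stack of finite type with a proper good moduli space $M^G(v)$. The line bundle $\LL$ and the function $\kappa$ descend to $M^G(v)$.
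\end{thm}
\begin{proof}
The stack is open and quasi-compact in the stack of objects of $\B$, by Propositions \ref{bounded} and \ref{open}. For a noetherian heart, an open quasi-compact semistable locus defined by an additive function with values in a totally ordered group has a separated good moduli space \cite[\S7]{AHH}. Its points are the S-equivalence classes, so $\kappa$ descends by additivity.

Automorphism groups are connected. A one-parameter subgroup splits an object into summands with $\theta=0$, so it acts trivially on the fibre of $\LL$. Hence the automorphism groups act trivially, and $\LL$ descends \cite[Thm.~10.3]{Al}.

For properness it suffices to extend a G-semistable family from a dense open subset of a smooth projective curve to the whole curve. Fix a point $q$ of that subset. The set $\{-p(F)\mid F\subset\E_q\}$ is nonnegative and well ordered. Indeed, the subobjects with $\theta$ bounded below form a tame set, by Lemma \ref{finite} and Proposition \ref{bounded} applied to their Harder--Narasimhan factors. So along an increasing sequence $p(F_j)$ the coordinates become constant one after the other.

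By Neumann's lemma \cite{Ne}, the monoid generated by a nonnegative well-ordered subset of an ordered group is well ordered. By (B2) and Lemma \ref{curve}(1), there is therefore an extension $\E$ for which $p(\Phi(\cO))=p(\Phi(\cO(kq)))$ is maximal. Suppose $F\subset\E_s$ has $p(F)>0$. The kernel of $\E\to\E_s/F$ is again a family, and it increases $p(\Phi(\cO))$ by $p(F)$. So all fibres of $\E$ are G-semistable.
\end{proof}

\section{Families of degree zero}
Let $T$ be a normal projective variety of dimension $m\ge1$, with function field $K$. Let $\zeta$ be a product of $m-1$ nef Cartier classes that is positive on ample divisors. Call a prime divisor $\xi$ \emph{visible} if $\xi\cdot\zeta>0$, and let $R_\xi$ be its local ring. Principal divisors have degree zero, so
$$k=\bigcap_{\xi\ \mathrm{visible}}R_\xi$$
is a field. It is algebraically closed in $K$ and different from $K$, hence has transcendence degree less than $m$. We may replace $T$ by its normalization in a finite extension of $K$; this does not change $\bar k$.

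Fix an algebraically closed field $\Omega\supset\bar K\otimes_{\bar k}\bar K$, with the two embeddings $p_1,p_2$ of $\bar K$. A complex $G$ over $\bar K$ is defined over $\bar k$ as soon as $p_1^*G\cong p_2^*G$. To see this, spread out the isomorphism and specialize the second factor at a general $\bar k$-point.

Consider a $K$-line with an $R_\xi$-lattice for each visible $\xi$, such that a nonzero vector $s$ generates almost all of them. Its \emph{degree} is $\sum_\xi\operatorname{ord}_\xi(s)\,\xi\cdot\zeta$. A \emph{model} of an object $E$ over $K$ is a family $\E$ with generic fibre $E$, over an open set whose complement has codimension $\ge2$. Models can be modified at finitely many $R_\xi$, and by (B2) filtrations of $E$ extend to them. We put $h_\sigma(\E)=\deg\lambda_\E(u_{\theta_\sigma})$, and omit $\sigma$ when it is fixed.

\begin{prop}\label{zero}
Let $\sigma\in\Sigma$ be rational. If a $\sigma$-semistable object $E$ over $K$ has a model with $h_\sigma(\E)=0$, then the hulls and the cycle forming $\kappa(E_{\bar K})$ are defined over $\bar k$.
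\end{prop}
The proof needs three lemmas.

\begin{lemma}\label{height}
If $E$ is semistable, then $h(\E)\ge0$ for every model. If $h(\E)=0$, the fibre $\E_\xi$ at the generic point of each visible $\xi$ is weakly semistable.
\end{lemma}
\begin{proof}
Approximate $\zeta$ by products of ample rational classes, and apply Lemma \ref{curve}(1) to general complete intersection curves. If $\E_\xi$ is not weakly semistable, its Harder--Narasimhan filtration gives $F\subset\E_\xi$ with $\theta(F)>0$. The kernel of $\E\to\E_\xi/F$ is then a model of degree $h(\E)-\theta(F)\,\xi\cdot\zeta$, so $h(\E)>0$.
\end{proof}

\begin{lemma}\label{constant}
Let $F$ be stable over $K$, with $F^\sharp=G_K$ for an object $G$ over $k$. Let $\F$ be a model with weakly semistable fibres at all visible $\xi$. Then there are a line $A$ with lattices and maps $\F\to A_\xi\otimes G$ over the visible $R_\xi$, extending $F\to F^\sharp$, whose cones have codimension $\ge3$ in both fibres.

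Let $S$ be a general intersection of $n-2$ members of $|H|$. Let $\mathcal Z\subset T\times X$ be the closure of the cycle $[F^\sharp/F]$, and put $I=\mathrm{pr}_{T*}(\mathcal Z\cdot(T\times S))$. For $u'\in K(X)_\Q$,
\begin{equation}\label{formula}
\deg\lambda_\F([\cO_S]u')=\chi(G|_S\cdot u')\deg A-\rk(u')\,I\cdot\zeta .
\end{equation}
In particular $h(\F)=I\cdot\zeta$, and this vanishes if and only if $[F^\sharp/F]$ is defined over $k$.
\end{lemma}
\begin{proof}
Over $R_\xi$ the module $\Hom(\F,R_\xi\otimes G)$ has rank one. It is free, because $\Ext^{-1}$ vanishes on the closed fibre. Let $A_\xi$ be its dual. A generator is nonzero on the closed fibre. There it maps a weakly semistable object to a stable one with the same $d$ and $c$, so its kernel and cokernel lie in $\N$.

For almost all $\xi$ these maps come from spreading out $F\to F^\sharp$. So the cones are supported on the union of $\mathcal Z$ and one closed set of codimension $\ge4$ in $T\times X$. The latter meets $T\times S$ only over a set of codimension $\ge2$. Over $R_\xi$ the restriction of the cone to $S$ thus has finite length, and its Euler characteristic is the multiplicity of $\xi$ in $I$. This gives \eqref{formula}, since a generator of the $k$-line $\det R\Gamma(G|_S\otimes u')$ is a generator at every visible $\xi$.

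For $u_\theta$ one has $\rk u'=-1$ and $\chi=0$. Finally, $I$ is the pullback of a general incidence hyperplane under the rational map given by the Chow coordinates of $[F^\sharp/F]$. So $I\cdot\zeta=0$ exactly when the ratios of these coordinates lie in $k$.
\end{proof}

\begin{lemma}\label{quiver}
Let $V=(V_i)$ be a finite-dimensional representation over $K$ of a quiver with finitely many vertices. Assume that $\theta(V)=\sum\theta_i\dim V_i=0$ for rational weights $\theta_i$, and that $\theta<0$ on all proper nonzero subrepresentations of $V_{\bar K}$. Suppose given lattices at the visible $\xi$, preserved by the arrows, with $-\sum\theta_i\deg\det V_i\le0$. Then $p_1^*V\cong p_2^*V$.
\end{lemma}
\begin{proof}
By noetherianity we may pass to a large finite set of arrows. By \cite{Ki}, the semi-invariants with values in the powers of $\bigotimes(\det V_i)^{-\theta_i}$ do not all vanish at a stable representation, and they separate stable representations up to isomorphism. Their values at $V$ are integral at every visible $\xi$. Since the degree is $\le0$, each nonzero value generates all these lattices. So the ratios of values of equal weight lie in $k$, and $p_1^*V$, $p_2^*V$ give the same point of King's moduli space.
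\end{proof}

\begin{proof}[Proof of Proposition \ref{zero}]
We use induction on $d(E)$, for all $\sigma$ at once. After a finite extension of $K$, extend a Jordan--H\"older filtration to $\E$. By Lemma \ref{height} every factor has $h=0$, so we may assume $E$ stable. By Lemmas \ref{height} and \ref{constant} it suffices to prove $p_1^*E^\sharp\cong p_2^*E^\sharp$.

The function $\sigma'\mapsto h_{\sigma'}(\E)$ is affine, nonnegative near $\sigma$, and zero at $\sigma$. Hence
\begin{equation}\label{allzero}
h_{\sigma'}(\E)=0\quad\text{for all }\sigma'\in\Sigma.
\end{equation}
Move $\sigma$ along a segment to a rational point $(D,w)$ with $B+D\in\frac12K_X+\Q H$, and then let $w\to\infty$. There are two cases.

\smallskip
(i) \emph{$E$ is stable along the whole path.} On the final ray the $\theta_{\sigma'}$ span all combinations of $a_0,a_1,a_2$ that vanish on $E$. By \eqref{allzero} the corresponding determinant lines have degree zero. By Lemma \ref{height}, Lemma \ref{large} applies to the fibres at visible $\xi$. Remove from $T$ a closed set containing no visible divisor, so that the base is smooth and the following holds. If $r(E)\ge0$, all fibres are sheaves. If $r(E)<0$, all fibres satisfy the two codimension bounds of Lemma \ref{large}(2).

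Put $\F=\E$ in the first case and $\F=\HH^0(\DD\E)$ in the second. Then $\F$ is a pure sheaf without torsion over the base. Let $F$ be its generic fibre and $S$ a sufficiently general surface. By Bertini's theorem $\F|_S$ is again a sheaf without torsion over the base. By Lemma \ref{large}(3), $F|_S=F^\sharp|_S$ is Gieseker stable; let $P$ be its Hilbert polynomial.

For $b\gg a\gg0$, the Kronecker module
$$H^0(F|_S(a))\otimes H^0(\cO_S(b-a))\to H^0(F|_S(b))$$
is stable and determines $F|_S$ \cite[Thms.~3.4 and 4.1]{AK}. The direct images of $\F|_S(a)$ and $\F|_S(b)$ provide lattices. The line in Lemma \ref{quiver} is $\lambda_{\F|_S}(u')$, where $u'=P(a)[\cO(b)]-P(b)[\cO(a)]$ has negative rank.

If $\F=\E$, this line has degree zero. Otherwise $\lambda_{\DD\E|_S}(u')$ has degree zero, by Serre duality. On the total space, $\HH^1(\DD\E)$ has codimension $\ge3$. The higher cohomology sheaves have codimension $\ge4$, because $E$ is pure. Computing as for \eqref{formula}, we get $\deg\lambda_{\F|_S}(u')=\rk(u')\,I'\cdot\zeta\le0$, where $I'$ is the effective divisor defined by $\HH^1(\DD\E)|_S$.

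In both cases Lemma \ref{quiver} gives $p_1^*F^\sharp|_S\cong p_2^*F^\sharp|_S$. We may take $S$ general for the pair $p_1^*F^\sharp$, $p_2^*F^\sharp$. These are then isomorphic by Lemma \ref{hull}(2), and $F^\sharp$ determines $E^\sharp$.

\smallskip
(ii) \emph{There is a first point $\sigma_0$ where $E$ is not stable.} It is rational, and $E$ is $\sigma_0$-semistable. Extend a $\sigma_0$-Jordan--H\"older filtration to $\E$, with factors $\F_j$. By \eqref{allzero} they have $h_{\sigma_0}=0$. By induction, after a finite extension, their generic hulls and cycles are defined over $k$. Let $G_1,\dots,G_s$ be the distinct hulls, with $G_{i(j)}$ that of the $j$-th factor, and let $A_j$ be given by Lemma \ref{constant}. Then \eqref{formula} yields
\begin{equation}\label{sum}
0=h_\sigma(\E)=-\sum_j\theta_\sigma(G_{i(j)})\deg A_j .
\end{equation}

Let $U\subset X_k$ be the complement of the cycles and of the sets $\Sing(G_i)$. For a $k$-algebra $R$, let $\cC_R$ be the extension closure of the $R\otimes G_i$ in the derived category of $U_R$. For a field $R$ it is abelian of finite length, by Lemma \ref{hull}(1). Now let $R$ be $K$ or a visible $R_\xi$. Outside a set of codimension $\ge4$ in $U_R$, the family $\E$ is an iterated extension of the $A_j\otimes G_{i(j)}$. By Lemma \ref{hull}(4) it extends uniquely to an object $\E'_R\in\cC_R$.

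We turn these objects into representations. Each $G_i$ has a projective cover $P_i=(P_{i,\alpha})_\alpha$ among the pro-objects of $\cC_k$ \cite{Ga}. On $\cC_R$ put
$$\omega_i=\varinjlim_\alpha\Hom(R\otimes P_{i,\alpha},-).$$
The $\Ext$ groups on $U$ commute with $R\otimes_k-$, and $\varinjlim\Ext^1(P_{i,\alpha},G_l)=0$. So $\omega_i$ is exact, takes values in free modules, commutes with base change, and satisfies $\omega_i(R\otimes G_l)=R^{\delta_{il}}$. The non-invertible morphisms between the $P_i$ make $\omega=(\omega_i)$ a functor to representations of a quiver with $s$ vertices.

Over $k$ this functor is fully faithful, so it is injective on $\Ext^1$ between simple objects. By linearity this injectivity persists over $\Omega$. The five lemma and induction on length then show that $\omega$ is bijective on maps from simple objects of $\cC_\Omega$. Hence it is bijective on subobjects, and, by considering graphs, fully faithful.

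Every subobject of $\E'_K\otimes\Omega$ in $\cC_\Omega$ agrees in codimension two with a subobject of $E_\Omega^\sharp$ in $\B$. Indeed, a simple subobject extends by Lemma \ref{hull}(1), and one continues with the hull of the quotient. Since $E$ is $\sigma$-stable, $V=\omega(\E'_K)$ is stable for the weights $\theta_\sigma(G_i)$. It has the lattices $\omega(\E'_{R_\xi})$, and $\det V_i=\bigotimes_{i(j)=i}A_j$. By \eqref{sum} and Lemma \ref{quiver}, $p_1^*V\cong p_2^*V$. Therefore $p_1^*E^\sharp$ and $p_2^*E^\sharp$ are isomorphic in codimension two, and so are isomorphic by Lemma \ref{hull}(1).
\end{proof}

\begin{corol}\label{num}
Let $\E$ be a family of semistable objects over a projective variety $T$.
\begin{enumerate}
\item $\LL$ is nef, and has degree zero on an irreducible curve if and only if $\kappa$ is constant on it.
\item The fibres of $\kappa$ are closed and have bounded degree.
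\item If $\dim T>0$ and $\LL$ is not big, a general point of $T$ lies on a curve along which $\kappa$ is constant.
\end{enumerate}
\end{corol}
\begin{proof}
Suppose $\kappa$ is constant on a dense open subset of a smooth projective curve mapping to $T$. After a finite cover, extend a generic Jordan--H\"older filtration over the curve. The factors have weakly semistable fibres, and their generic hulls and cycles are defined over $k=\C$. Lemma \ref{constant} gives $\deg\LL=0$. With Lemma \ref{curve} and \eqref{constr} this proves (1) and (2).

For (3), normalize $T$. Let $A$ be ample and let $e<m$ be the numerical dimension of $\LL$. Then $\zeta=\LL^eA^{m-1-e}$ satisfies $\LL\cdot\zeta=0$ and $A\cdot\zeta>0$. By Proposition \ref{zero}, after a finite cover, $\kappa$ is constant on the general fibres of the rational map defined by $k\subset K$. These have positive dimension.
\end{proof}

\section{The Uhlenbeck compactification for tilt stability}
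\subsection{Local theta functions}
Let $S$ be a smooth projective surface and $\mathfrak D$ the stack of complexes on $S$ without negative self-extensions \cite{Lie}. It is algebraic, locally of finite type, with affine diagonal. Let $G=\bigoplus G_i^{m_i}$, where the $G_i$ form a semibrick with extension closure $\cC$. We say that an object of $\cC$ has \emph{type $G$} if the sum of its composition factors is $G$.

The group $\Lambda=\operatorname{Aut}G=\prod GL(m_i)$ is reductive. By \cite[Thm.~1.1]{AHR} there is an affine \'etale morphism
$$f\colon[\Spec A/\Lambda]\to\mathfrak D$$
sending a fixed point $o$ to $G$ and inducing an isomorphism of stabilizers there. Let $N\subset\Spec A$ be the fibre of the quotient map to $\Spec A^\Lambda$ that contains $o$.

\begin{lemma}\label{chart}
Geometric points of $N$ map to objects of type $G$. Each object of type $G$ has a unique lift along $f$ lying in $[N/\Lambda]$. In an algebraic family of objects of type $G$, these lifts vary continuously in the classical topology.
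\end{lemma}
\begin{proof}
Let $\Theta=[\mathbb A^1/\mathbb G_m]$. A map $\Theta^a\times\Spec R\to\mathfrak D$ that is the constant family $G$ over the origin has a unique lift passing through $o$. Indeed, by \'etaleness it lifts uniquely to the formal neighbourhood of the origin. As $f$ is affine and the lift is equivariant, it is given by polynomials. Note also that $o$ is the only point of $N$ mapping to $G$, since such a point has a stabilizer of dimension $\dim\Lambda$ and so is fixed.

By the Rees construction, maps $\Theta\to\mathfrak D$ with central fibre $G$ are the weighted filtrations in $\cC$ with graded object $G$. The Hilbert--Mumford criterion degenerates every point of $N$ to $o$. This proves the first assertion, and shows that the lifts of an object $E$ in $[N/\Lambda]$ are exactly those obtained from its filtrations with graded object $G$.

Two such filtrations $F_\bullet,F'_\bullet$ define a map $\Theta^2\to\mathfrak D$ with central fibre $G$, through the bigraded Rees object $\bigoplus F_a\cap F'_b$. (Diagrams in $\cC$ are homotopy coherent, as negative $\Ext$ groups vanish.) Its lift restricts on $\Theta\times1$ and $1\times\Theta$ to the lifts of the two filtrations. So these agree at $(1,1)$, which proves uniqueness.

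Finally, consider a family of type $G$ over a smooth pointed curve. Some $G_i$ maps nontrivially to the generic fibre. After rescaling, the map is nonzero on the special fibre, hence injective in $\cC$. By induction the family is locally an iterated extension of constant families $G_i$, and its Rees family lifts. Thus, over any base, the closed set of lifts in the \'etale pullback of $f$ maps bijectively to the base and satisfies the valuative criterion of properness. It is therefore homeomorphic to the base.
\end{proof}

\begin{prop}\label{local}
Let $\E$ be a family of semistable objects over a smooth projective variety $T$, and let $Z$ be a connected component of a fibre of $\kappa$. There are an analytic neighbourhood $U$ of $Z$, on which a power of $\LL$ is trivial, and a holomorphic map $g\colon U\to\C^l$ with $g^{-1}(0)=Z$.
\end{prop}
\begin{proof}
Functions descend along proper modifications of $T$. So we may assume that $Z$ is either $T$ or a simple normal crossing divisor. Let $G=\bigoplus G_i^{m_i}$ be the first entry of $\kappa$ on $Z$. Let $Y\subset X$ be the union of the support of the second entry and the sets $\Sing(G_i)$.

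\smallskip
(i) \emph{Construction of the functions.} For $z\in Z$, the complex $\E_z$ is an iterated extension of the $G_i$ outside $Y$ and a set of codimension $\ge4$. So $\Sing(\E_z)\setminus Y$ has codimension $\ge4$. By Lemma \ref{hull}(4), $\E_z$ is such an extension on the whole complement of $Y\cup\Sing(\E_z)$.

Call a smooth complete intersection surface $S$ \emph{admissible} if it misses $Y$, the $G_i|_S$ form a semibrick, and the closed set
$$Z_S=\{z\in Z\mid S\cap\Sing(\E_z)\ne\emptyset\}$$
has codimension $\ge2$ in $Z$. By Lemma \ref{hull}(2) and a dimension count, a sufficiently general surface is admissible, and its set $Z_S$ misses a prescribed point. For $z\in Z\setminus Z_S$ the object $\E_z|_S$ has type $G|_S$.

Choose a chart $f$ at $G|_S$. A multiple of $u$ is divisible by $[\cO_S]$. So a power $\LL^{a}$ is the pullback of a determinant line bundle on $\mathfrak D$. The group $\Lambda$ acts trivially on its fibre at $o$, because $\theta(G_i)=0$. Hence this bundle has an invariant section $\tau_S$ on $\Spec A$ that is nonzero at $o$, and therefore on all of $N$. By Lemma \ref{chart}, $\tau_S^{\pm1}$ and the elements of $A^\Lambda$ give holomorphic sections of $\LL^{\pm a}$ and holomorphic functions near $Z\setminus Z_S$.

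All of these extend to a neighbourhood of $Z$. If $Z=T$ this is Hartogs' theorem. Otherwise expand such a section as $\sum g_j(x)y^j$ along a component $y=0$ of $Z$. The $g_j$ extend across $Z_S$. By the maximum principle they are locally bounded by their suprema on a compact set disjoint from $Z_S$, so the series still converges. The extensions along two components agree, since $Z_S$ is nowhere dense in their intersection.

Thus $\tau_S$ trivializes $\LL^a$ near $Z$. We also obtain two kinds of functions near $Z$: the elements of $A^\Lambda$, and the ratios $\tau_S^{a'}/\tau_{S'}^{a}$ for pairs of admissible surfaces. They are constant on the compact connected set $Z$, and we subtract these constants.

\smallskip
(ii) \emph{The functions cut out $Z$.} Fix $z\in Z$ and use only surfaces with $z\notin Z_S$. The germs of their functions lie in the henselization of $\cO_{T,z}$. By noetherianity and compactness of $Z$, it suffices to show that their common zero locus is the germ of $Z$. If it is not, there is a smooth projective pointed curve $(\Gamma,q)\to(T,z)$, not mapping into $Z$, on whose germ they all vanish. Then $\deg\LL|_\Gamma>0$ by Corollary \ref{num}. After a finite cover, extend a generic Jordan--H\"older filtration over $\Gamma$, with factors $\F_j$.

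Take $S$ sufficiently general also for the generic fibres of the $\F_j$ and their hulls. The germ of $\Gamma$ maps to $[N/\Lambda]$, so the restriction to $S$ of the geometric generic fibre has type $G|_S$. Lemma \ref{hull}(2) and uniqueness of composition factors show that each of these hulls is one of the $G_i$.

Lemma \ref{constant} now gives maps $\F_j\to A_j\otimes G_{i(j)}$ over $\Gamma$, whose cones have codimension $\ge3$ in every fibre. As $\theta(G_i)=0$, their determinants on $S$ define a rational section $\tau^0_S$ of $\LL^a|_\Gamma$. It is a unit at each point of $\Gamma$ where $S$ misses the supports of the cones. We choose $S$ so that $q$ is such a point.

Near $q$, the lift of Lemma \ref{chart} is the one given by the Rees family of this filtration. An invariant section of a line bundle of weight zero on $\Theta$ is determined by its value at the origin, where the lift is the constant $o$. Hence $\tau_S$ is a nonzero constant multiple of $\tau_S^0$ near $q$.

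Since $\deg\LL|_\Gamma>0$, the section $\tau_S^0$ has a zero $q'$. Choose $S'$ in the same way, missing the supports of the cones at $q'$ as well. Then $(\tau_S^0)^{a'}/(\tau^0_{S'})^a$ is a nonzero rational function vanishing at $q'$. So it is not constant near $q$, a contradiction.
\end{proof}

\subsection{Semiampleness of $\LL$}
\begin{thm}\label{semiample}
For every family of semistable objects over a normal complete variety $T$, the line bundle $\LL$ is semiample.
\end{thm}
\begin{proof}
Semiampleness descends along proper surjections onto normal spaces, by Stein factorization and norms. So we may assume $T$ smooth and projective. Call the connected components of the fibres of $\kappa$ \emph{classes}. Fix a class $Z$ and take $g\colon U\to\C^l$ from Proposition \ref{local}. As $Z$ is compact, we may shrink $U$ so that $g$ is proper over a ball $\Delta$.

We claim that every class passing close enough to $Z$ lies in $g^{-1}(\frac12\Delta)$. Otherwise there are classes $Z_j$ that approach $Z$ and meet the boundary of this set. They have bounded degree. So, along a subsequence, their irreducible components converge as cycles. Let $A$ be ample. Each component $W$ of positive dimension has $\LL\cdot A^{\dim W-1}\cdot W=0$. As $\LL$ is nef, the same holds for every component of the limit, and $\LL$ is numerically trivial there. The limit is connected and meets $Z$, so it lies in $Z$ by Corollary \ref{num}(1). But it also meets the boundary, a contradiction.

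The map $g$ is constant on any class contained in $U$. Conversely, the connected components of the fibres of $g$ are projective, and a power of $\LL$ is trivial on them, so they lie in classes. Over a smaller ball, therefore, the fibres of the Stein factorization of $g$ are exactly the classes. These factorizations glue to a holomorphic map $\pi\colon T\to\bar T$ with $\pi_*\cO_T=\cO_{\bar T}$. The space $\bar T$ is compact and Hausdorff, since distinct classes have disjoint saturated neighbourhoods. A power of $\LL$ descends to a line bundle $\bar\LL$ on $\bar T$.

As an image of $T$, the space $\bar T$ is Moishezon. So it is a proper algebraic space and $\pi$ is algebraic \cite[Thm.~7.3]{Ar}. Let $W\subset\bar T$ be irreducible and closed of positive dimension, and choose a subvariety $T_1\subset T$ mapping generically finitely onto it. A general point of $T_1$ lies on no curve in $T_1$ contracted by $\pi$. By Corollary \ref{num}, $\LL|_{T_1}$ is nef and big, so $\bar\LL^{\dim W}\cdot W>0$. By the Nakai--Moishezon criterion for algebraic spaces \cite[Thm.~3.11]{Ko}, $\bar\LL$ is ample.
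\end{proof}

\subsection{Construction of $M^U(v)$}
Let $M$ be the normalization of $M^G(v)_{\rm red}$, and let $M^s(v)\subset M^G(v)$ be the open subspace of stable objects.

\begin{defin}
The Uhlenbeck space of class $v$ is
$$M^U(v)=\operatorname{Proj}\bigoplus_{j\ge0}H^0(M,\LL^j).$$
\end{defin}

\begin{thm}\label{main}
The line bundle $\LL$ is semiample on $M$. So $M^U(v)$ is a normal projective scheme, with a surjective morphism $\gamma\colon M\to M^U(v)$. The fibres of $\gamma$ are the connected components of the fibres of $\kappa$. On the locus of saturated stable objects, $\gamma$ is an open immersion.
\end{thm}
\begin{proof}
We cover $M$ by complete families. Consider first the closure of the G-stable locus in the stack, with the scalar automorphisms removed. It has a proper good moduli space, and a dense saturated open substack with trivial stabilizers. By the reduction of stabilizers of Edidin and Rydh \cite{ER}, it receives a morphism from a proper Deligne--Mumford stack that is an isomorphism over this open substack. Cover the components of that stack by smooth projective varieties on which the scalar gerbe is generically trivial. By regularity the gerbe is then trivial, so these varieties carry families.

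Every point of $M^G(v)$ is represented by a direct sum of G-stable objects. Taking direct sums of the above families for the various classes, we cover $M^G(v)$ by countably many complete families. Hence each irreducible component is the image of a smooth projective variety carrying a family. By Theorem \ref{semiample} and normality, $\LL$ is semiample on $M$.

The fibres of $\gamma$ are connected, and Corollary \ref{num}(1) identifies them. Let $E$ be saturated and stable. Any $E'$ of class $v$ with $\kappa(E')=\kappa(E)$ embeds in $E$ and has the same Hilbert polynomial, so $E'\cong E$. Thus $\gamma$ is quasi-finite on this locus, and Zariski's main theorem applies.
\end{proof}

\begin{corol}\label{proj}
The normalization of $M^s(v)$ is quasi-projective. If every semistable object of class $v$ is stable, then $M^s(v)$ is a projective scheme.
\end{corol}
\begin{proof}
Stability can be read off from $\kappa$, so the preimage of $M^s(v)$ in $M$ is a union of fibres of $\gamma$. Choose $u_d\in K(X)_\Q$ with $\chi(F\cdot u_d)=d(F)$, and put $u_a=P_v(a)u_d-d(v)[\cO(a)]$. Since $\chi(v\cdot u_a)=0$, a multiple of $\lambda(u_a)$ descends to a line bundle $\mathcal A$ on $M^s(v)$.

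The stable objects with hull $G$ are the kernels of epimorphisms $G\to Q$ with $Q\in\N$. They are parametrized by a projective Quot scheme of $\HH^0(G)$. On it $\lambda(u_d)$ is numerically trivial, since a one-parameter family of supports sweeps out a set of codimension $\ge2$. So $\mathcal A$ is numerically a positive multiple of Grothendieck's line bundle $\det H^0(Q(a))$, which is ample for $a\gg0$. The hulls form a bounded family, so one value of $a$ serves for all of them.

Thus $\mathcal A$ is ample on the fibres of $\gamma$ in the stable locus, hence relatively ample there. So $\mathcal A\otimes\LL^j$ is ample on the normalization of $M^s(v)$ for $j\gg0$. If all semistable objects are stable, $M^s(v)=M^G(v)$ is proper, and ampleness descends along its finite surjective normalization map.
\end{proof}

\section{Concluding remarks}
Suppose $r(v)>0$, $B\in\frac12K_X+\Q H$ and $t$ is large. The semistable objects are then the $2$-semistable sheaves of \cite{P2}, where a projective moduli space for them is constructed when $n=3$. In this chamber Theorem \ref{main} gives a contraction of the normalized Gieseker space in every dimension. It also continues that space across all the walls with $t>0$.

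Two finer questions are not answered here. First, we prove semiampleness only after normalization. Normality is needed because the local theta functions are extended by Hartogs' theorem on a resolution; in \cite{GT} one likewise passes to weakly normal schemes. Second, we do not claim that the fibres of $\kappa$ are connected. So the hull of the graded object and the cycle determine a point of $M^U(v)$ up to finitely many choices.

\end{document}
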